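\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{defn*}{Definition}
\newtheorem{hyp}[thm]{Hypotheses}
\newtheorem{convention}[thm]{Convention}

\newcommand{\one}{\mathbf{1}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Mod}{Mod}
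\DeclareMathOperator{\Spc}{Spc}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\thick}{thick}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Free}{Free}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\fib}{fib}

\title{A periodicity theorem for commutative ring spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the periodicity theorem of Hopkins and Smith from the sphere to every commutative ring spectrum. A thick subcategory generated by a non-zero perfect module is either minimal or has a generator carrying a central self-map which is neither nilpotent nor invertible. No finiteness hypothesis is needed. Any two points of the Balmer spectrum are separated by iterating such self-maps, and these self-maps compute the supports arising from actions of the module category.
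\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The thick subcategories one meets in practice come from self-maps. Over a commutative ring every thick subcategory of perfect complexes is generated by Koszul complexes \cite{Nee}, \cite{Tho}. In the modular representation theory of $p$-groups the cones of cohomology classes play the same part \cite{BCR}. For finite spectra the endomorphisms of the unit are almost all nilpotent, and they are replaced by the periodicity theorem of Hopkins and Smith \cite{HS}: a finite $p$-local spectrum of type $n$ has a non-nilpotent self-map whose cone has type $n+1$.

These examples lie behind two theories of support. Benson, Iyengar, and Krause \cite{BIK} begin with a ring of central self-maps, and their localization functors are telescopes. Balmer and Favi \cite{BF} begin with the spectrum of prime tensor ideals \cite{BaSpec}. Stevenson \cite{Ste} extended their construction to actions of tensor triangulated categories, and showed that it agrees with that of \cite{BIK} when the derived category of a noetherian ring acts. The second theory is canonical, but it does not tell us how to find the points of the spectrum or the associated idempotents.

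Sanders \cite{San} proposed looking for the points by iterating Balmer's comparison map \cite{BaSSS}, using central self-maps of objects with smaller and smaller support. To ask whether this procedure finds every point is to ask for a periodicity theorem. Besides the examples above, the answer is known to be positive for rational ring spectra with noetherian homotopy \cite{Mat} and for regular ones \cite{DS}, where the endomorphisms of the unit already suffice. The self-maps of finite $G$-spectra are studied in \cite{BHLM}. We answer the question for the modules over an arbitrary commutative ring spectrum.

Let us fix a commutative (that is, $\mathbb{E}_\infty$) ring spectrum $A$. We write $\Perf(A)$ for its category of perfect modules and $\Spc(A)$ for the Balmer spectrum of that category.

\begin{defn*}[\ref{defn_central}]
A self-map $v\colon \Sigma^d y\to y$ of even degree of a perfect module is \emph{central} if $v\otimes 1-1\otimes v$ is nilpotent on $y\otimes y$.
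\end{defn*}

A central self-map is nilpotent or invertible at each point in the support of $y$, and its cone $y/v$ is supported where it is nilpotent. Elements of $\pi_*A$ of even degree and $v_n$-self-maps are examples. Our main result is the following.

\begin{thm*}[\ref{thm_periodicity}]
For a non-zero perfect $A$-module $x$ the following are equivalent:
\begin{itemize}
\item[$(i)$] $\thick(x)$ has a proper non-zero thick subcategory;
\item[$(ii)$] some $y$ with $\thick(y)=\thick(x)$ has a central self-map which is neither nilpotent nor invertible.
\end{itemize}
If $x$ is killed by a power of a prime number, then one can take $y=x$.
\end{thm*}

For the sphere this is the existence of periodic self-maps. In general there are enough self-maps to see the whole spectrum. Let the \emph{Koszul sets} be the smallest collection of subsets of $\Spc(A)$ which contains $\Spc(A)$, and which contains $\supp(y/v)$ whenever it contains $\supp y$ and $v$ is central.

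\begin{thm*}[\ref{thm_separation}]
Given distinct points of $\Spc(A)$, there is a perfect module whose support is a Koszul set containing both, with a central self-map that is nilpotent at one of the points and invertible at the other.
\end{thm*}

We deduce that, for any action of $\Mod(A)$, the support at a visible point is computed by inverting self-maps (Corollary \ref{cor_actions}). We also obtain information on the comparison map $\rho\colon\Spc(A)\to\Spec^h\pi_*A$.

\begin{cor*}[\ref{cor_generic}]
If a prime number is nilpotent in $\pi_0A$, then the fibre of $\rho$ over each minimal prime is a single point. In particular, if every homogeneous element of $\pi_*A$ is nilpotent or invertible, then $\Perf(A)$ has no proper non-zero thick subcategory.
\end{cor*}

The proof has two halves. The first turns ``regular functions'' on a closed subset of the spectrum into self-maps. Its tool is Jeff Smith's idempotent in the group ring of a symmetric group \cite{HS}, \cite{Rav}, applied to a pencil of complexes over the projective line. Kuhn and Lloyd \cite{KL} have also used these idempotents to convert dimension counts into vanishing statements. The second half shows that regular functions separate points. Here we build $A$ by attaching $\mathbb{E}_\infty$-cells and imitate the proof of Kostant and Rosenlicht that unipotent orbits are closed \cite{Ros}. Cell attachments and unipotence already appear in Mathew's rational argument \cite{Mat}. In positive characteristic one cannot expect enough maps to graded fields, see \cite{Rie} and \cite{BHR}, so we work with Balmer's homological residue fields throughout.

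The paper is laid out as follows. Sections \ref{sec_prelims} and \ref{sec_central} collect what we need about residue fields and central self-maps. Section \ref{sec_smith} introduces the idempotents, and Section \ref{sec_poly} uses them to control the points of a polynomial ring. Self-maps are constructed in Section \ref{sec_functions}. After treating free algebras in Section \ref{sec_free}, we prove the main theorems in Section \ref{sec_main}. The applications are in Section \ref{sec_relation}.

We should also say what is not done here. We use the nilpotence and periodicity theorems for the sphere and the chromatic Nullstellensatz \cite{BSY}, and give no new proof of them. The argument needs an $\mathbb{E}_\infty$-structure and generation by the unit. It does not classify localizing subcategories.

\section{Preliminaries on homological residue fields}\label{sec_prelims}

\begin{convention}
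A \emph{ring} is a commutative ring spectrum. An \emph{algebra} over a ring is an $\mathbb{E}_1$-algebra unless we say otherwise. Every perfect module is a retract of a finite cell complex, and every thick subcategory of perfect modules is an ideal. The letter $k$ denotes $\bQ$ or $\bF_p$.
\end{convention}

A \emph{point} $P$ of a ring $B$ is a maximal Serre $\otimes$-ideal in the category of finitely presented functors on $\Perf(B)$. We use the following facts from \cite{BaNil} and \cite[\S\S2, 3, 5]{BaSupp}.
\begin{itemize}
\item[(a)] There is a locally coherent Grothendieck tensor category $\cA_P$ and a coproduct preserving homological tensor functor $h_P\colon\Mod(B)\to\cA_P$ with flat values. Perfect modules have finitely presented image. Each finitely generated subobject of $h_P(X)$ is the image of a map from a perfect module to $X$. All this holds for any Serre $\otimes$-ideal. Maximality says that every non-zero finitely presented object of $\cA_P$ generates $\one$ as a Serre $\otimes$-ideal.
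\item[(b)] Taking the kernel of $h_P$ on $\Perf(B)$ is a surjection from the set of points onto $\Spc(B)$. We write $\supp y$ for the set of points with $h_P(y)\neq0$. Then $\supp y\subseteq\supp y'$ if and only if $y\in\thick(y')$.
\item[(c)] Given $B\to B'$, each point $\fq$ of $B'$ \emph{lies over} a point $P$ of $B$. Base change induces a faithful, exact, colimit preserving tensor functor $\cA_P\to\cA_\fq$.
\end{itemize}
We say that something holds \emph{at} $P$ if it holds after applying $h_P$. A map is \emph{nil} at $P$ if one of its tensor powers vanishes at $P$. The next lemma is a form of Balmer's nilpotence theorem \cite{BaNil}.

\begin{lem}\label{lem_nil}
\begin{itemize}
\item[$(1)$] At any point, a map $\one\to Y$ is either monic or nil. A map $x\to\one$ with $x$ perfect is either epic or nil, and it is epic if and only if its dual is monic.
\item[$(2)$] Suppose we have a family of maps $\one\to Y_i$ such that no finite tensor product of members, with repetitions allowed, is null. Then there is a point at which they are all monic.
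\end{itemize}
\end{lem}
\begin{proof}
Let $u\colon\one\to Y$, and work modulo any Serre $\otimes$-ideal. By flatness, the finitely presented objects $N$ with $u^{\otimes n}\otimes N=0$ for some $n$ form a Serre $\otimes$-ideal. It contains each finitely generated subobject of $\ker u$. This proves the first part of (1), and the rest follows by dualizing the triangle on $x\to\one$.

For (2), close the family under tensor products. By Zorn's lemma choose a Serre $\otimes$-ideal maximal among those modulo which no member vanishes, and pass to the quotient. For each finitely presented $N\neq0$, some member $u'$ factors through a map $\one\to y$, with $y$ perfect, whose image lies in the ideal generated by $N$. If a member $u$ had non-zero kernel, we could take $N\subseteq\ker u$ and obtain $u^{\otimes n}\otimes u'=0$. So all members are monic. The image just mentioned is therefore $\one$, and our ideal is maximal.
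\end{proof}

In particular a non-zero algebra is non-zero at some point, and its unit is monic at every such point. Tensoring with a perfect module $y$ is faithful at each point of $\supp y$.

\begin{lem}\label{lem_KP}
There is an algebra $K_P$, non-zero at $P$ and at no other point, whose unit factors through every map $\one\to y$ to a perfect module which is monic at $P$.
\end{lem}
\begin{proof}
Embed $\one$ in an injective object $J$ of $\cA_P$, let $E$ represent $\Hom(h_P(-),J)$, and put $K_P=\End(E)$. Since $E$ is non-zero at $P$, so is $K_P$. If $u\colon \one\to y$ is monic at $P$ then $u\otimes E$ is split, which gives the factorization. If $K_P$ is non-zero at $Q$, then every such $u$ is monic at $Q$. Hence every map of perfect modules vanishing at $P$ vanishes at $Q$, and $P=Q$ by maximality.
\end{proof}

Thus an algebra $C$ is non-zero at $P$ exactly when $K_P\otimes C\neq0$. Given $B\to B'$, a $B'$-algebra is non-zero at $P$ exactly when it is non-zero at some point over $P$.

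By Lemma \ref{lem_nil} the proper finitely generated subobjects of $\one\in\cA_P$ are nilpotent ideals. Their union $\fn_P$ is therefore the largest proper subobject, and $\Omega_P=\one/\fn_P$ is simple. We denote by $\kappa_*(P)$ the graded endomorphism ring of $\Omega_P$, and by $\kappa(P)$ the field in degree zero. These are functorial in the pointed ring. An element of $\pi_*B$ has a \emph{value} in $\kappa_*(P)$, which vanishes exactly when the element is nil.

Finitely many elements $c_i\in\kappa_*(P)$ can always be \emph{represented}: there are a perfect $x$ and maps $t\colon x\to\one$ and $g_i\colon\Sigma^{|c_i|}x\to\one$, with $t$ epic at $P$ and $g_i=c_it$ modulo $\fn_P$. To see this, apply (a) to a finitely generated subobject of a sum of shifts of $\one$ which maps onto the graph of $(c_i)$.

\begin{lem}\label{lem_indep}
A map $\sigma\colon \one^n\to Y$ is monic at $P$ if and only if its components are linearly independent over $\kappa(P)$ in $\Hom(\one,\Omega_P\otimes h_PY)$. In that case $h_P(\sigma)$ remains monic after tensoring with any object of $\cA_P$.
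\end{lem}
\begin{proof}
Passing to a filtered colimit, we may assume $Y$ is perfect. Then $\sigma$ is monic if and only if the cokernel $M$ of $h_P(\sigma^\vee)$ vanishes. Linear independence says that $\Omega_P\otimes M=0$. As $M$ is finitely presented, this forces $M=IM$ for a nilpotent $I\subseteq\fn_P$, and so $M=0$. The last claim holds because the cone of $\sigma$ has flat image.
\end{proof}

\begin{lem}\label{lem_dominance}
Let $P_1$ and $P_2$ be points of commutative $B$-algebras $B_1$ and $B_2$ lying over $P$. Every minimal prime of $\kappa(P_1)\otimes_{\kappa(P)}\kappa(P_2)$ is the kernel of the map to $\kappa(\fq)$, for some point $\fq$ of $B_1\otimes_BB_2$ over $P_1$ and $P_2$. In particular such points exist.
\end{lem}
\begin{proof}
Let $f=\sum c_\alpha\otimes c'_\alpha$ be non-zero. Represent the $c_\alpha$ and $c'_\alpha$ and dualize, obtaining maps $u_\alpha\colon\one\to y_1$ and $u'_\alpha\colon\one\to y_2$. The map $\psi_f=\sum u_\alpha\otimes u'_\alpha$ is nil at a point over $P_1$ and $P_2$ exactly when $f$ vanishes there. Let $\eta$ be the unit of $K_{P_1}\otimes_BK_{P_2}$. We claim $\psi_f\otimes\eta\neq0$.

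Put $M_i=y_i\otimes_{B_i}K_{P_i}$ and $U_i=\Hom(\one,\Omega_P\otimes h_PM_i)$. By Lemma \ref{lem_indep}, if $\psi_f\otimes\eta=0$ then $\sum[u_\alpha]\otimes[u'_\alpha]=0$ in $U_1\otimes_{\kappa(P)}U_2$. The linear map
\[
U_1\to\Hom(\one,\Omega_{P_1}\otimes h_{P_1}M_1)
\]
sends $[u_\alpha]$ to $c_\alpha\theta$ for one fixed $\theta\neq0$, and similarly for $U_2$. So $f=0$, which proves the claim.

Tensor products of maps $\psi_f$ represent the products of the $f$. Apply Lemma \ref{lem_nil}(2) to $\eta$ and the $\psi_f$ with $f$ outside the given minimal prime. At the resulting point the kernel is contained in that prime, and so equals it.
\end{proof}

\begin{lem}\label{lem_field}
Suppose an algebra $K$, with $\pi_*K$ a graded field, is non-zero at $P$. Then $\fn_P=0$, and a map of perfect modules vanishes at $P$ if and only if it vanishes after tensoring with $K$.
\end{lem}
\begin{proof}
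For $g\colon x\to\one$ the map $K\otimes g$ is zero or split epic. In the first case $g$ vanishes at $P$. In the second it is not nil, so it is epic.
\end{proof}

By the nilpotence theorem \cite{DHS}, \cite{HS}, this applies to every point of the sphere $\bS$. So these points correspond to $\bQ$ and the Morava $K$-theories $K(p,n)$ for $1\leq n\leq\infty$, where $K(p,\infty)=\bF_p$. At each of them the unit is simple. Hence at any point of any ring, a finite spectrum has a finite filtration whose quotients are shifts of $\one$.

\section{Central self-maps}\label{sec_central}

All self-maps have even degree. A set $Z$ of points is \emph{closed} if $Z=\bigcap_{y\in\cY}\supp y$ for a non-empty family $\cY$ of perfect modules closed under tensor products.

\begin{lem}\label{lem_spread}
If a self-map $w$ of a perfect module $Y$ is nilpotent at every point of $Z$, then $w\otimes y$ is nilpotent for some $y\in\cY$. If $Z$ is covered by supports of perfect modules, then finitely many of them cover $\supp y$ for some $y\in\cY$.
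\end{lem}
\begin{proof}
Apply Lemma \ref{lem_nil}(2) to the map from $\one$ to the telescope of $w$ on $\End(Y)$, together with the units of the $\End(y)$. Some tensor product of these is null, and multiplying the factors gives the first claim. The second is compactness of the constructible topology on the Balmer spectrum.
\end{proof}

\begin{defn}\label{defn_central}
Self-maps $v$ of $y$ and $v'$ of $y'$ of the same degree \emph{agree at} $P$ if $v\otimes1-1\otimes v'$ is nilpotent at $P$. We call $v$ \emph{central at} $P$ if it agrees with itself there, and \emph{central} if $v\otimes1-1\otimes v$ is nilpotent. By Lemma \ref{lem_spread} this means that it is central at every point.
\end{defn}

Suppose $v$ and $v'$ agree at a point where $y$ and $y'$ are non-zero. By faithfulness both are central there, and one is nilpotent if and only if the other is. Powers and tensor products of central self-maps are central.

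If $v$ is central, then $v\otimes1$ is nilpotent on $y\otimes(y/v)$, since a power of it is divisible by $1\otimes v$. So $v$ is nilpotent at the points of $\supp(y/v)$ and invertible elsewhere. It also follows that $y[v^{-1}]$ is the finite localization of $y$ away from $y/v$.

The next argument is that of \cite[\S3]{HS}.

\begin{lem}\label{lem_HS}
Let $v$ be a central self-map of a perfect module $Y$ which is killed by a power of $p$. Every $y\in\thick(Y)$ has a self-map $w$ such that $w\otimes1=1\otimes v^q$ on $y\otimes Y$ for some $q\geq1$.
\end{lem}
\begin{proof}
In a ring where $p$ is nilpotent, commuting elements with nilpotent difference have equal $p^n$th powers for large $n$. So the claim holds for $Y$.

Suppose it holds for $(y,w)$ and $(y',w')$, with the same $q$. The commuting self-maps of $y^\vee\otimes y'$ induced by $w$ and $w'$ become equal after tensoring with $Y$. Their difference is therefore nilpotent. After passing to powers, $fw=w'f$ for all $f\colon y\to y'$. So $w$ restricts to retracts of $y$, and we can choose a compatible self-map $w''$ of the cone of $f$. The difference $w''\otimes1-1\otimes v^q$ belongs to an endomorphism of a triangle which is zero on the other two vertices, so its square is zero. Passing to a further power finishes the proof.
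\end{proof}

\section{Idempotents in symmetric groups}\label{sec_smith}

In this section $B$ is an algebra over $\bZ_{(p)}$ or $\bQ$, in the sense that the appropriate integers are invertible in $\pi_0B$. In the rational case choose any $p$.

For $l\geq1$ consider the partition $\lambda=((p-1)l,(p-1)(l-1),\dots,p-1)$, say of $N$. None of its hook lengths is divisible by $p$, so the associated central idempotent $e_l$ lies in $\bZ_{(p)}[\Sigma_N]$. Write $e_l(x)$ for the corresponding summand of $x^{\otimes N}$. We say $e_l$ \emph{kills} $x$ if $e_l(x)=0$.

Suppose $x'\to x\to x''$ is short exact at $P$. By flatness $h_P(x)^{\otimes N}$ has an equivariant filtration with associated graded $h_P(x'\oplus x'')^{\otimes N}$. So at $P$ the idempotent $e_l$ kills $x$ if and only if it kills $x'\oplus x''$. Shifting a summand of $x$ by an even amount does not affect whether $x$ is killed.

\begin{lem}\label{lem_smith}
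The idempotent $e_l$ kills every retract of a cell complex with fewer than $l$ cells. It does not kill $\one^l$ at any point. Consequently, if $\one^r\to x$ is monic at some point and $x$ has $n$ cells, then $r\leq n$.
\end{lem}
\begin{proof}
The cell filtration of $x$ induces a finite filtration of $e_l(x)$, so we may assume $x$ is a sum of $a$ even and $b$ odd shifts of $\one$. Then $e_l$ acts by an idempotent matrix over $\bZ_{(p)}$. By the hook theorem \cite{BR} this matrix vanishes if and only if $\lambda_{a+1}>b$. That holds if $a+b<l$ and fails if $(a,b)=(l,0)$. For the last statement take $l=n+1$.
\end{proof}

\begin{lem}\label{lem_detect}
Let $\gamma\colon x\to\one$ be a map of perfect modules. For any point there are $l$ and $j$ such that, at this point,
\begin{equation}\label{eq_threshold}
e_l\text{ kills }x\oplus\one^j\text{ but not }x\oplus\one^{j+1}.
\end{equation}
Put $Y=e_l(\fib(\gamma)\oplus\one^{j+1})$. At any point where \eqref{eq_threshold} holds, $Y$ is zero if $\gamma$ is epic and non-zero if $\gamma$ is zero.
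\end{lem}
\begin{proof}
The existence of $l$ and $j$ follows from Lemma \ref{lem_smith}. Where $\gamma$ is epic, $x$ is an extension of $\one$ by $\fib(\gamma)$, so $Y$ vanishes together with $e_l(x\oplus\one^j)$. Where $\gamma$ is zero, $x$ is a quotient of $\fib(\gamma)$, so $Y$ maps onto $e_l(x\oplus\one^{j+1})$.
\end{proof}

Rationally, the following consequence is due to Hyslop \cite{Hys}.

\begin{cor}\label{cor_distinguish}
Given distinct points $P$ and $Q$, some perfect module vanishes at exactly one of them.
\end{cor}
\begin{proof}
The unit of $K_P$ is monic at $P$ and zero at $Q$. Factoring it through a perfect module and dualizing, we find $\gamma\colon x\to\one$ which is epic at $P$ and zero at $Q$. Choose $l$ and $j$ for $P$. If \eqref{eq_threshold} fails at $Q$ we are done. Otherwise the module $Y$ of the lemma will do.
\end{proof}

\section{Points of polynomial rings}\label{sec_poly}

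Let $d$ be even, and suppose that $d=0$ or that $B$ is a $k$-algebra. There is then a polynomial ring $B[\lambda]$ with $|\lambda|=d$, obtained by base change from $\Sigma^\infty_+\mathbb{N}$ or from the commutative dg algebra $k[\lambda]$.

\begin{lem}\label{lem_graph}
For every point $P$ of $B$ and every $b\in\kappa_d(P)$ there is a point of $B[\lambda]$ over $P$ at which $\lambda$ has the value $b$.
\end{lem}
\begin{proof}
Represent $b$ by $t$ and $g$, and write $K=K_P$. Choose $\psi\colon x^\vee\to K$ such that $\psi t^\vee$ is the unit, and put $\beta=\psi g^\vee\in\pi_dK$. Then $\beta\equiv b$ modulo $\fn_P$. Let $M$ be the cone of right multiplication by $\lambda-\beta$ on $K[\lambda]$.

As a $B$-module $M\simeq K$. So the $B[\lambda]$-algebra $\End_{K[\lambda]}(M)$ is non-zero at $P$, and hence at some $\fq$ over $P$. This algebra is built from two shifts of $M$, so $M$ is non-zero at $\fq$.

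Suppose $\lambda\neq b$ in $\kappa_*(\fq)$. Then $\lambda-\beta$ is a unit of $h_\fq(K[\lambda])$ modulo $\fn_\fq$. Since $\one$ is finitely presented, it is a unit modulo a nilpotent subobject of $\fn_\fq$. So multiplication by it is invertible at $\fq$, a contradiction.
\end{proof}

We next show that a point of a polynomial ring is determined by the equations its coordinates satisfy. The key is a dimension count.

\begin{lem}\label{lem_generic}
Let $K$ be a field, $B$ a commutative $K$-algebra, and $V$ an integral affine $K$-variety with function field $L$. Let $Y$ be a perfect module over $B\otimes_K\mathcal{O}(V)$ whose restriction to some $p_0\in V(K)$ is zero. Suppose $\fq$ is a point of $B\otimes_KL$, over a point $P$ of $B$, at which a transcendence basis of $L/K$ is algebraically independent over $\kappa(P)$. Then $Y$ vanishes at $\fq$.
\end{lem}
\begin{proof}
Let $r=\dim V$, which we may assume is positive. Blowing up $p_0$ and normalizing gives a divisorial valuation $\nu$ of $L/K$ centred at $p_0$. Choose $t_1,\dots,t_{r-1}\in L$ with algebraically independent residues at $\nu$, and put $K'=K(t_1,\dots,t_{r-1})$. Then $\nu$ is a closed point of the regular projective curve $X$ over $K'$ with function field $L$. By Riemann--Roch there is a finite map $f\colon X\to\mathbb{P}^1_{K'}$ whose only pole is $\nu$.

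The rational map from $X$ to $V$ is defined near $\nu$. By the localization theorem \cite{NeeLoc}, the pullback of $Y'=Y\oplus\Sigma Y$ extends to a compact object $\bar Y$ of $\Mod(B)\otimes_K\mathrm{QCoh}(X)$. It vanishes at $\nu$, so $\mathcal{C}=f_*\End(\bar Y)$ has zero fibre at $\infty$. Therefore
\[
C=\Gamma(\mathbb{A}^1,\mathcal{C})\simeq\Gamma(\mathbb{P}^1,\mathcal{C})
\]
is perfect over $B\otimes_KK'$. It is an algebra over $B\otimes_KK'[f]$, and it maps to $\End(Y')\otimes L$.

Clearing denominators, choose a finite cell complex $W$ of graded modules over $B[t_0,\dots,t_{r-1}]$ which has $C$ as a retract after inverting all non-zero forms over $K$ and setting $t_0=1$. After multiplying by suitable forms $h_1$ and $h_2$, the unit of $C$ lifts to an element $w$ of $W$, and $f$ lifts to an endomorphism $F$ of positive weight. The weight $n$ part $W_n$ is a cell complex over $B$ with $O(n^{r-1})$ cells. It contains at least $cn^r$ elements $t^\alpha F^jw$, for some $c>0$ and all large $n$.

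These elements map to the multiples $h_1t^\alpha(h_2f)^j$ of the unit of $\End(Y')\otimes L$. The values of these scalars at $\fq$ are linearly independent over $\kappa(P)$. If $Y$ were non-zero at $\fq$, the elements would therefore define a map to $W_n$ which is monic at $P$, by Lemma \ref{lem_indep}. For large $n$ this contradicts Lemma \ref{lem_smith}.
\end{proof}

\begin{prop}\label{prop_poly}
Let $B$ be a commutative $k$-algebra and let $z=(z_1,\dots,z_m)$ be variables of degree zero. Two points of $B[z]$ over $P$ which determine the same prime $\fp\subseteq\kappa(P)[z]$ are equal.
\end{prop}
\begin{proof}
Otherwise, by Corollary \ref{cor_distinguish}, we can name the points so that some perfect $Y$ is non-zero at $\fq_1$ and zero at $\fq_2$. We make a base change which turns $\fq_2$ into a rational point.

Start with a copy $B'=B[z']$ of $B[z]$ and its point $P'=\fq_2$. Using Lemma \ref{lem_graph}, adjoin variables $c$ whose values are the coefficients of a finite set of generators of $\fp$. Let $K$ be the residue field of $k[z',c]$ at the kernel of evaluation at $P'$. It is obtained from $k[z',c]$ by localizing and taking a Koszul complex on regular parameters, so it is non-zero at $P'$. Replace $B'$ by $B'\otimes_{k[z',c]}K$ and lift $P'$.

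Now $z'$ defines a point $p_0\in\mathbb{A}^m(K)$, and the restriction of $Y$ to $p_0$ vanishes at $P'$. After a finite localization of $B'$ this restriction is zero. The generators of $\fp$ define a subscheme of $\mathbb{A}^m_K$ containing $p_0$. Let $V$ be a reduced irreducible component through $p_0$.

A component of $V_{\kappa(P')}$ is a component of $V(\fp)_{\kappa(P')}$, so its generic point comes from a minimal prime of $\kappa(P')\otimes_{\kappa(P)}\kappa(\fq_1)$. By Lemma \ref{lem_dominance} this generic point is realized by a point of $B'[z]$ over $P'$ and $\fq_1$. As above, that point lifts to $B'\otimes_KK(V)$. Lemma \ref{lem_generic} says that $Y$ vanishes there, a contradiction.
\end{proof}

\begin{cor}\label{cor_amalg}
Let $B$ be a commutative $k$-algebra, $D$ a commutative $B$-algebra, and $z_1,z_2,\ldots\in\pi_0D$. Suppose $\fq_1$ and $\fq_2$ lie over $P$, and the values of the $z_i$ at these two points satisfy the same relations over $\kappa(P)$. Then there is a point of $D\otimes_BD$ over $\fq_1$ and $\fq_2$ at which every $z_i\otimes1-1\otimes z_i$ is nil.
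\end{cor}
\begin{proof}
By Lemma \ref{lem_nil}(2), applied to the units of the $K_{\fq_j}$ and of the endomorphism algebras of the cones of the differences, it is enough to treat $z_1,\dots,z_m$. By Lemma \ref{lem_graph}, lift both points to points of $D[T_1,\dots,T_m]$ at which $T_i=z_i$. The lifts lie over the same point of $B[T]$ by Proposition \ref{prop_poly}. Now apply Lemma \ref{lem_dominance} over $B[T]$.
\end{proof}

\section{From functions to self-maps}\label{sec_functions}

\begin{hyp}\label{hyp_Z}
We fix a ring $A$ and a non-empty closed set $Z=\bigcap_{y\in\cY}\supp y$. We assume that $A$ is rational, or that it is $p$-local and $p$ is nil at all points of $Z$. In this section we also assume that all of $Z$ lies over one point of $\bS$.
\end{hyp}

\begin{defn}
A perfect module $x$ is \emph{uniform} if, for all $l$, $m$, $j$ and every finite spectrum $W$, the idempotent $e_l$ kills $(W\otimes x^{\otimes m})\oplus\one^j$ at all points of $Z$ or at none.

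A \emph{function} on $Z$ consists of a uniform $x$ and maps $t\colon x\to\one$ and $g\colon\Sigma^dx\to\one$ which represent an element $b(P)\in\kappa_d(P)$ at every $P\in Z$.
\end{defn}

Taking tensor powers replaces $b$ by a power, so we may always assume $d$ is even. We begin with the case in which a polynomial ring on a class of degree $d$ is available.

\begin{prop}\label{prop_pencil}
Let $b$ be a function of even degree $d$, and $B$ a commutative $A$-algebra. Suppose $d=0$ or $B$ is a $k$-algebra. Then there is a $B[\lambda]$-algebra $C$ such that:
\begin{itemize}
\item[$(1)$] $C$ is perfect over $B$ and non-zero at all points of $B$ over $Z$;
\item[$(2)$] $\lambda=b(P)$ at every point of $B[\lambda]$ over $P\in Z$ at which $C$ is non-zero.
\end{itemize}
\end{prop}
\begin{proof}
Consider graded modules over $B[s,\lambda]$, where both variables have weight one and $s$ has degree zero. Form the pencil
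\[
\gamma=sg-\lambda t\colon\Sigma^dx(-1)\longrightarrow\one .
\]
For each $N\geq1$ choose $l$ and $j$ satisfying \eqref{eq_threshold} for $x^{\otimes N}$. By uniformity one choice works at all points of $Z$. Put
\[
\bar Y_N=e_l\bigl(\fib(\gamma^{\otimes N})\oplus\one^{j+1}\bigr).
\]

Killing $s$ and inverting $\lambda$ is a tensor functor to $\Mod(B)$ which sends $\gamma$ to $-t$. Since $t$ is epic on $Z$, Lemma \ref{lem_detect} shows that the image of $\bar Y_N$ vanishes over $Z$. After tensoring $\bar Y_N$ with a member of $\cY$, this image is zero. Then $\lambda$ is nilpotent on $\bar Y_N/s$, so $\bar Y_N/s$ is a retract of $\bar Y_N/(s,\lambda^M)$ for some $M$ and lives in finitely many weights. Thus $s$ is an equivalence in large weights. Each weight is perfect over $B$. So the perfect $B[\lambda]$-module $Y_N$ obtained by setting $s=1$ is perfect over $B$, and so is $C_N=\End_{B[\lambda]}(Y_N)$.

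Consider a point of $B[\lambda]$ over $P\in Z$. If $\lambda\neq b(P)$ there, then $\gamma$ is epic and every $Y_N$ vanishes. If $\lambda=b(P)$, then $\gamma^{\otimes N}$ vanishes for large $N$, and $Y_N$ is non-zero. By Lemma \ref{lem_graph} there is a point of the second kind over each point of $B$ above $Z$. So the supports of the $C_N$ cover the preimage of $Z$. Finitely many suffice by Lemma \ref{lem_spread}, and we let $C$ be their product.
\end{proof}

Let us regard $\lambda$ as a self-map of the $B$-module $C$. A non-zero algebra is non-zero at some point, so we can apply (2) to $C$ with $\lambda$ inverted. This shows that $\lambda$ is nilpotent at a point over $P$ exactly when $b(P)=0$. In the same way, given two maps $B\to B'$ of commutative $A$-algebras, the two base changes of $\lambda$ agree at all points over $Z$. In particular $\lambda$ is central at these points.

Over the sphere there is no polynomial ring on a class of non-zero degree. We therefore need a way to lift self-maps from mod $p$ homology. It rests on vanishing lines, as does the construction of $v_n$-self-maps in \cite{HS}.

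\begin{prop}\label{prop_lift}
Let $E$ be an $\mathbb{E}_3$-ring spectrum and let $\beta\in H_*(E;\bF_p)$ be a primitive element of even degree. There are a non-zero finite $p$-torsion spectrum $W$ and an integer $q\geq1$ such that $\beta^q\otimes1$ is the Hurewicz image of an element of $\pi_*(E\otimes\End W)$.
\end{prop}
\begin{proof}
Let $\bar H$ be the fibre of $\bS\to\bF_p$. Replacing $\beta$ by $\beta^p$, the Leibniz rule lets us assume that $d_2\beta=0$ in the Adams spectral sequence. Put $d=|\beta|$. The image of $\beta$ in $\pi_{d-1}(\bar H\otimes E)$ then lifts to $\bar H^{\otimes3}\otimes E$. By compactness it factors through a map $\alpha\colon S^{d-1}\to V$ of Adams filtration at least two, with $V$ finite and $p$-local.

The cone $X$ of $\alpha$ maps to $E$, and the composite $X\to\bF_p\otimes E$ is the projection to $S^d$ followed by $\beta$. Write $\Free$ for the free $\mathbb{E}_3$-algebra. It suffices to lift a power of the generator of $\Free(S^d)$ to $\Free(X)\otimes\End W$.

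We work in $\bF_p$-synthetic spectra \cite{Pst}, \cite[\S9]{BHS}. We index spheres by stem and filtration, so that $\Sigma S^{a,s}=S^{a+1,s-1}$. The map $\alpha$ lifts to $S^{d-1,2}\to\nu V$, and the cone $\tilde X$ of this lift has top cell $S^{d,1}$. Choose $N\geq1$ so that $\nu V$ has cells $S^{a,0}$ with $a\geq d-N$.

Let $W$ be a non-zero finite spectrum whose cohomology is free over a large subalgebra $A(m)$ of the Steenrod algebra \cite{Mit}. By \cite{MW} we can arrange that the Adams $E_2$-term of $\End W$ vanishes above a line of slope $\epsilon<1/N$. By $\tau$-completeness there is then a constant $c$ with
\[
\pi_{a,s}(\nu\End W)=0\qquad\text{for }s>\epsilon a+c .
\]

Filter $\Free(\tilde X)$ by the number of factors $\nu V$. In weight $q$ the $j$th layer is a colimit, over a configuration space, of copies of $(\nu V)^{\otimes j}\otimes(S^{d,1})^{\otimes(q-j)}$. So its cells are $S^{a+i,\,q-j-i}$ with $a\geq dq-jN$ and $i\geq0$. Let $\sigma$ be the generator in layer zero. The obstruction to lifting $\sigma^q\otimes1$ through the $j$th layer has bidegree $(dq-1,q+1)$. The group containing it is built from groups $\pi_{a,s}(\nu\End W)$ with $a<jN$ and $s>j$. These vanish for $j\geq j_0$, where $j_0$ does not depend on $q$.

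It remains to pass the first $j_0$ layers. The spectral sequence of the filtration on $\Free(\tilde X)\otimes\nu\End W$ is multiplicative, the class $\sigma^2\otimes1$ is central, and a power of $p$ is zero. By the Leibniz rule some power of $\sigma\otimes 1$ survives the first $j_0$ pages. The filtration is finite in each weight, so this power lifts. Now invert $\tau$.
\end{proof}

\begin{thm}\label{thm_function}
Let $b$ be a function on $Z$. There is a perfect $A$-module $Y$, non-zero at all points of $Z$, with a central self-map which is nilpotent at $P\in Z$ if and only if $b(P)=0$.
\end{thm}
\begin{proof}
By Lemma \ref{lem_spread} it is enough to produce a self-map which is central at the points of $Z$. If $A$ is rational, apply Proposition \ref{prop_pencil} with $B=A$.

Suppose $Z$ lies over $K(p,n)$ with $n<\infty$. Choose a finite spectrum $W$ of type $n$ with a self-map $v$ acting on $K(n)$-homology as a power of $v_n$ \cite{HS}. The evaluation map $\varepsilon\colon W^\vee\otimes W\to\one$ is epic on $Z$, and $\varepsilon(1\otimes v)$ is a unit multiple of it at each point. Replace $b$ by a power whose degree is a multiple of $|v|$. Tensor one of $t$ and $g$ with $\varepsilon$, and the other with $\varepsilon(1\otimes v^r)$ for suitable $r$. This gives a function of degree zero with the same zeros as $b$, and Proposition \ref{prop_pencil} applies with $B=A$.

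Finally suppose $Z$ lies over $\bF_p$. Apply Proposition \ref{prop_pencil} to $B=A\otimes\bF_p$, noting that every point of $Z$ lifts to $B$. By Lemma \ref{lem_spread} there is $y\in\cY$ with the following properties:
\begin{itemize}
\item $\supp(y\otimes\bF_p)\subseteq\supp C$;
\item $\lambda$ is central on $C\otimes y$;
\item the two base changes of $\lambda$ on $C\otimes y$ to $A\otimes\bF_p\otimes\bF_p$ agree at all points.
\end{itemize}
Let $\xi$ be the fibre map of the unit of $\End(y)$. By \cite[Theorem 1.5]{Bur} the cone $E$ of $\xi^{\otimes4}$ is an $\mathbb{E}_3$-algebra over $A$. It is perfect and has the same support as $y$.

Lemma \ref{lem_HS} gives a self-map $w$ of $E\otimes\bF_p$ with $w\otimes1=1\otimes\lambda^q$. Put $\beta=w(1)$. Restricting this equation along the unit shows that multiplication by $\beta$ satisfies it too. The two images of $\beta$ in $\pi_*(E\otimes\bF_p\otimes\bF_p)$ therefore differ by an element which is nilpotent at every point, and hence nilpotent. So a $p$-power of $\beta$ is primitive.

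Proposition \ref{prop_lift} now gives a self-map of $Y=E\otimes W$ whose base change to $B$ is a power of $\beta$. That base change agrees with a power of $\lambda$. So the self-map is central on $Z$ and is nilpotent exactly where $b$ vanishes.
\end{proof}

\section{Free algebras}\label{sec_free}

Let $G$ be the free commutative $k$-algebra on a class $w$ of degree $j\in\{1,2\}$. We show that the augmentation of $G$ is cut out by the elements of positive degree. This needs an argument at odd primes, where $\pi_*G$ has exterior generators with non-trivial Massey powers.

\begin{prop}\label{prop_free}
Let $D$ be a commutative $G$-algebra, and $\fq$ a point of $D$ at which all elements of $\pi_{>0}G$ are nil. Then $D\otimes_Gk$ is non-zero at $\fq$.
\end{prop}
\begin{proof}
Let $I$ be the fibre of $G\to k$, and let $T$ be the filtered module $(I^{\otimes s})_{s\geq0}$. Its spectral sequence converges to $\pi_*G$. It has $E_2=\mathrm{Cotor}_\Gamma(k,k)$, where $\Gamma=\pi_*(k\otimes_Gk)$.

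The ring $k\otimes_Gk$ is free on a class of degree $j+1$. So $\Gamma$ is a tensor product of polynomial and exterior algebras on primitive generators \cite[I, \S4]{CLM}, and $E_2$ is again such a tensor product. Each element of degree $n$ in a basis of the primitives contributes a generator in filtration one and stem $n-1$. If $k=\bF_p$ with $p$ odd and $n$ is even, it also contributes a polynomial generator in filtration two and stem $pn-2$.

We claim the spectral sequence collapses. This is clear for $k=\bQ$. For $k=\bF_p$ the primitives are indexed by the admissible Dyer--Lashof sequences $J$ of excess at least $j+1$. The generators of $\pi_*G$ are the corresponding classes $Q^Jw$, together with the classes $\beta Q^{n/2}Q^Jw$ when $p$ is odd and $|Q^Jw|=n-1$ is odd \cite[I, \S4]{CLM}. Hence $E_2$ and $\pi_*G$ have the same Poincar\'e series.

Suppose now that $K_\fq\otimes_Gk=0$. By compactness there is a finite cell $G$-module $c$ and a map $c\to I$ such that $c\to G$ becomes split epic over $K_\fq$. Let $N\geq1$ bound the dimensions of the cells of $c$, and choose $N'>2N$. Let $b_1,\dots,b_m$ be the polynomial generators of $E_2$ in stems less than $N'$, and lift $b_i$ to $\pi_*I^{\otimes s_i}$. Write $G(s)$ for the free filtered module generated in filtration $s$, and put
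\[
M=T\otimes\bigotimes_i\mathrm{cone}\bigl(b_i\colon\Sigma^{|b_i|}G(s_i)\to T\bigr).
\]
The underlying module of $M$ is the Koszul complex $\bar M=\bigotimes_iG/b_i$. It is non-zero at $\fq$ by hypothesis.

Tensoring the layers of $M$ with $k$ gives a complex of cofree $\Gamma$-comodules which resolves the tensor product of the cones of the $b_i$. Since the $b_i$ form a regular sequence, $E_2(M)=E_2/(b_1,\dots,b_m)$. Only finitely many exterior generators lie in stems below $N'$. So there is an $s_0$ such that $E_2(M)$ vanishes in filtration $s$ and stem $a$ whenever $a<(s-s_0)N'/2$.

The complex $X=c^{\otimes n}\otimes\bar M$ has cells of dimension at most $nN+N_0$, with $N_0$ independent of $n$. The comodule $\pi_*(k\otimes_GX^\vee)$ is filtered by trivial ones. So for large $n$ the group $E_2(X^\vee\otimes M)$ vanishes in stem zero for all $s\geq n$. It follows that the image of
\[
\pi_0(X^\vee\otimes\Fil^nM)\longrightarrow\pi_0(X^\vee\otimes\Fil^{n-1}M)
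\]
lifts to every $\Fil^s$. This image is zero, as the connectivity of $\Fil^sM$ tends to infinity.

The map $c^{\otimes n}\otimes\bar M\to\bar M$ lifts to $\Fil^nM$, so it is null. It is also split epic over $K_\fq$. Thus $\bar M$ vanishes at $\fq$, a contradiction.
\end{proof}

\section{The periodicity theorem}\label{sec_main}

We keep $A$ and $Z$ as in Hypotheses \ref{hyp_Z}, but no longer assume that $Z$ lies over one point of $\bS$.

\begin{defn}
The closed set $Z$ is \emph{rigid} if, for every perfect module which is non-zero on all of $Z$, each central self-map is nilpotent at all points of $Z$ or at none.
\end{defn}

Until the end of Theorem \ref{thm_rigid} we assume that $Z$ is rigid. Then $Z$ does lie over one point of $\bS$. Indeed, if the least height $n$ occurring in $Z$ is finite and positive, then a $v_n$-self-map of a type $n$ spectrum is central and is invertible precisely at the points of height $n$. So Theorem \ref{thm_function} applies and gives:
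\begin{equation}\label{eq_const}
\text{a function on $Z$ vanishes at all points or at none.}
\end{equation}

\begin{prop}\label{prop_finite}
If $Z$ lies over $K(p,n)$ with $n<\infty$, then $Z$ is a single point.
\end{prop}
\begin{proof}
We first show that $\fn_P=0$ for $P\in Z$. Let $E_n$ be Morava $E$-theory and $R=L_{K(n)}(A\otimes E_n)$. By \cite[Theorem 5.1]{BSY} there is a perfect ring $\Lambda$ of Krull dimension zero and a map $R\to E(\Lambda)$ of rings which detects nilpotence. In particular, base change along it does not kill the non-zero algebra $L_{K(n)}(K_P\otimes E_n)$. So $K_P\otimes_AK'\neq0$, where $K'$ is the Morava $K$-theory of $E(\Lambda)$, with homotopy $\Lambda[u^{\pm1}]$. This remains true after localizing at some prime of $\Lambda$, and then Lemma \ref{lem_field} applies.

We now prove, by induction on $m$, that a map $f$ from an $m$-cell complex $x$ to a shift of $\one$ is zero at all points of $Z$ or at none. Applying the induction hypothesis to the duals of the attaching maps of $x$, each of these is zero everywhere or monic everywhere. So $h_P(x)$ has finite length, and its composition factors are shifts of $\one$. The number of factors whose symmetry has a given sign is independent of $P$. Hence $x$ is uniform.

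Let $x'\subseteq x$ be the subcomplex on the first $m-1$ cells. By induction we may assume that $f|_{x'}$ vanishes on $Z$. The projection $t$ to the top cell is zero everywhere or epic everywhere. In the first case $x'\to x$ is epic and $f$ vanishes on $Z$. In the second, $f$ factors through $t$ at each point, so $t$ and $f$ define a function and \eqref{eq_const} applies.

By duality, the same maps of perfect modules vanish at all points of $Z$. So $Z$ is a single point.
\end{proof}

In the remaining cases $Z$ lies over the point of $\bS$ given by $k=\bQ$ or $\bF_p$. Call a map of rings $F\to A$ \emph{constant} if all points of $Z$ lie over the same point of $F$. Modules induced from $\Perf(F)$ are then uniform.

Fix a constant map $F\to A$, and let $P_0$ be the image of $Z$. Suppose the map extends over a cell attachment
\[
F'=F\otimes_{\Sym(S^{d-1})}\bS\longrightarrow A .
\]
Our goal is to show that $F'\to A$ is constant. The next lemma is the analogue of the fact that a non-zero ideal which is stable under a unipotent group contains an invariant function.

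\begin{lem}\label{lem_unipotent}
Let $x$ be a perfect $F$-module and $f\colon x\to F'$ an $F$-linear map. The induced map $A\otimes_Fx\to A$ is nil at all points of $Z$ or at none.
\end{lem}
\begin{proof}
Write $h=h_{P_0}$, $\Omega=\Omega_{P_0}$ and $O=h(F')$. Placing $S^{d-1}$ in filtration one gives an exhaustive filtration of $F'$ with layers $F\otimes(S^d)^{\otimes n}_{h\Sigma_n}$. The attaching map is null in $A$, so this filtration splits after base change to $A$. Its connecting maps therefore vanish at $P_0$. The layers are filtered colimits of modules induced from finite spectra, and the image under $h$ of such a module is an iterated extension of shifts of $\one$. So $\Omega\otimes O$ is built from shifts of $\Omega$ by extensions, sums and quotients. Consequently every non-zero subquotient of $\Omega\otimes O$ contains a shift of $\Omega$.

For $P\in Z$ let $\phi_P\colon\cA_{P_0}\to\cA_P$ be the induced functor. Multiplication gives a map
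\[
\mu_P\colon\phi_P(O)=h_P(A\otimes_FF')\longrightarrow\one\longrightarrow\Omega_P .
\]
Let $I_P\subseteq O$ be the largest subobject such that $\mu_P$ kills $\phi_P(I_P)$. The map in the statement is nil at $P$ exactly when $h(f)$ lands in $I_P$. So we must show that each $I_P$ equals $I=\bigcap_{P\in Z}I_P$.

Note that $O/I$ is a quotient of $\Omega\otimes O$. If $I_Q\neq I$, there is thus a monomorphism $\iota\colon\Sigma^j\Omega\to I_Q/I$. By fact (a) we can find a perfect $F$-module $x'$, with maps $g\colon x'\to F'$ and $t\colon x'\to\Sigma^jF$, such that $t$ is epic at $P_0$ and $g\equiv\iota t$ modulo $I$. At $P\in Z$ the composite $\mu_P\phi_P(\iota)$ descends to an element $b(P)\in\kappa_j(P)$, which is represented by the base changes of $t$ and $g$.

Thus $b$ is a function on $Z$. It vanishes at $Q$, but it does not vanish everywhere because $\iota\neq0$. This contradicts \eqref{eq_const}.
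\end{proof}

\begin{prop}\label{prop_cell}
The map $F'\to A$ is constant.
\end{prop}
\begin{proof}
Let $P,Q\in Z$. Put $B=A\otimes k[u^{\pm1}]$ with $|u|=2$, and choose a point $\bar Q$ of $B$ over $Q$. The attaching map is null in $B$, so $F'\otimes_FB$ is a free commutative $B$-algebra $B\{z\}$ on one generator. By periodicity $B\{z\}\simeq B\otimes_kG$, with $G$ as in Section \ref{sec_free}. Take a homogeneous basis of the part of $\pi_*G$ in positive even degrees, and multiply by powers of $u$ to obtain elements $z_1,z_2,\ldots$ of degree zero.

Put $D=A\otimes_FB$, which is an algebra over $B\{z\}$. For $P'\in Z$ let
\[
\fa(P')\subseteq\kappa(\bar Q)[z_1,z_2,\dots]
\]
be the ideal of polynomials vanishing at all points of $D$ over $P'$ and $\bar Q$. Such points exist by Lemma \ref{lem_dominance}, since $F\to A$ is constant.

We claim that $\fa(P')$ is independent of $P'$. Given a polynomial $f$, represent its coefficients and dualize. This gives a perfect $B$-module $y$ and a map $\psi_f\colon B\{z\}\to y\otimes_BB\{z\}$, which is nil at a point over $\bar Q$ exactly when $f$ vanishes there. Suppose $f\in\fa(P')$. By Lemma \ref{lem_nil}(2), for some $n$ the element of
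\[
\pi_0(F'\otimes_FM),\qquad M=y^{\otimes n}\otimes_BK_{\bar Q},
\]
determined by $\psi_f^{\otimes n}$ becomes zero in $K_{P'}\otimes_FM$. By compactness it comes from $F'\otimes_Fx$, for a perfect $F$-module $x$ mapping to $M$, and already vanishes in $K_{P'}\otimes_Fx$.

So the dual map $x^\vee\to F'$ induces a map which is zero at $P'$. By Lemma \ref{lem_unipotent} the induced map is nil at any other $P''\in Z$. Hence $\psi_f^{\otimes n}$, tensored with the unit of $K_{\bar Q}$, is nil at every point over $P''$ and $\bar Q$. That unit is monic at these points, so $f\in\fa(P'')$. This proves the claim.

Choose a prime $\fp$ minimal over the common ideal. Apply Lemma \ref{lem_nil}(2) to the $\psi_f$ with $f\notin\fp$ and the unit of $K_P\otimes_FK_{\bar Q}$. We obtain a point $\fq_1$ of $D$, over $P$ and $\bar Q$, at which the ideal of relations among the $z_i$ is $\fp$. Likewise there is such a point $\fq_2$ over $Q$ and $\bar Q$. Corollary \ref{cor_amalg} gives a point $\fq$ of $D\otimes_BD$, over $\fq_1$ and $\fq_2$, at which all $z_i\otimes1-1\otimes z_i$ are nil.

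It follows that the kernel of multiplication $\pi_*(G\otimes_kG)\to\pi_*G$ is nil at $\fq$. For generators of odd degree one sees this by squaring. The class $w=z\otimes1-1\otimes z$ defines a map $G\to G\otimes_kG$ which carries $\pi_{>0}G$ into this kernel. By Proposition \ref{prop_free} the point $\fq$ lifts to
\[
(D\otimes_BD)\otimes_Gk\simeq D\otimes_{B\{z\}}D .
\]
This ring receives a map from $A\otimes_{F'}A$. So $P$ and $Q$ lie over the same point of $F'$.
\end{proof}

\begin{thm}\label{thm_rigid}
A rigid closed set is a single point.
\end{thm}
\begin{proof}
By Proposition \ref{prop_finite} we may assume that $Z$ lies over $\bQ$ or $\bF_p$. By the small object argument, $\bS\to A$ is a transfinite composite of cell attachments. The map $\bS\to A$ is constant. Constancy is preserved at successor stages by Proposition \ref{prop_cell}. It is preserved at limit stages because every map of perfect modules is defined at an earlier stage. So the identity of $A$ is constant.
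\end{proof}

We now drop all hypotheses on $A$, and put the result in a form which also allows self-maps to be inverted.

\begin{thm}\label{thm_general}
Let $P$ be a point of a ring $A$, and $\cY$ a non-empty class of perfect modules which are non-zero at $P$. Suppose $\cY$ is closed under
\begin{itemize}
\item tensor products,
\item passing to a perfect module with the same support, and
\item passing from $y$ to $y/v$, when $v$ is central and nilpotent at $P$.
\end{itemize}
Let $\cV$ be the class of central self-maps of members of $\cY$ which are invertible at $P$. Then $P$ is the only point at which every member of $\cY$ is non-zero and every member of $\cV$ is invertible.
\end{thm}
\begin{proof}
Let $A'$ be the finite localization of $A$ away from the cones of the members of $\cV$ and of the integers which are invertible at $P$. The set in question is the closed set $Z$ of points of $A'$ defined by $\cY$. Either $A'$ is rational, or it is $p$-local and $y/p\in\cY$ for all $y\in\cY$. So it suffices to show that $Z$ is rigid.

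Let $\lambda$ be a central self-map of a perfect $A'$-module which is non-zero on $Z$. After adding its suspension, we may assume that this module is $A'\otimes Y$ with $Y\in\Perf(A)$ \cite{NeeLoc}. Then $\lambda$ is defined, and central, after localizing away from finitely many of the cones. Tensor the corresponding self-maps together. Using compactness of the constructible topology, we obtain a self-map $v\in\cV$ of some $y\in\cY$ such that:
\begin{itemize}
\item $Y$ is non-zero at each point of $\supp y$ where $v$ is invertible;
\item $\lambda\otimes1$ is defined on $Y\otimes y[v^{-1}]$, commutes with $v$, and is central at these points.
\end{itemize}
For large $N$ the map $\lambda\otimes v^N$ comes from a self-map $w$ of $Y\otimes y$. Increasing $N$, we may assume that $w$ is the product of $v$ with a self-map commuting with $v$. Then $w$ is nilpotent wherever $v$ is.

So $w'=w\oplus0$ is a central self-map of $(Y\otimes y)\oplus y/v$. This module has the same support as $y$, so it lies in $\cY$. On $Z$ the map $w'$ is nilpotent exactly where $\lambda$ is. If $w'$ is nilpotent at $P$, then its cone lies in $\cY$ and it is nilpotent on all of $Z$. Otherwise $w'\in\cV$ and it is invertible on all of $Z$. Thus $Z$ is rigid.
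\end{proof}

\begin{thm}\label{thm_periodicity}
Let $A$ be a commutative ring spectrum. For a non-zero perfect $A$-module $x$ the following are equivalent:
\begin{itemize}
\item[$(i)$] $\thick(x)$ has a proper non-zero thick subcategory;
\item[$(ii)$] some $y$ with $\thick(y)=\thick(x)$ has a central self-map which is neither nilpotent nor invertible.
\end{itemize}
If $x$ is killed by a power of a prime number, then one can take $y=x$.
\end{thm}
\begin{proof}
Given $(ii)$, the cone of the self-map is non-zero and has smaller support than $x$, which gives $(i)$. Suppose $(ii)$ fails. Then for any $P\in\supp x$ the class of modules with support $\supp x$ satisfies the hypotheses of Theorem \ref{thm_general}, and $\cV$ consists of isomorphisms. So $\supp x=\{P\}$ and $(i)$ fails. The last statement follows from Lemma \ref{lem_HS}.
\end{proof}

\begin{thm}\label{thm_separation}
Given distinct points of $\Spc(A)$, there is a perfect module whose support is a Koszul set containing both, with a central self-map that is nilpotent at one of the points and invertible at the other.
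\end{thm}
\begin{proof}
Lift the two primes to points $P$ and $Q$. Koszul sets are closed under intersection, since a central self-map stays central after tensoring with any perfect module. So Theorem \ref{thm_general} applies to the class $\cY$ of modules whose support is a Koszul set containing $P$.

Suppose some such Koszul set misses $Q$. In its construction, consider the first step at which $Q$ is lost. This step uses a self-map which is nilpotent at $P$ and invertible at $Q$. If no such set misses $Q$, then some member of $\cV$ is not invertible at $Q$, and so is nilpotent there.
\end{proof}

\section{Relation to supports and to the comparison map}\label{sec_relation}

We first return to the supports of \cite{BF} and \cite{Ste}. Suppose the closure $\cV(P)$ of $P\in\Spc(A)$ is the support of a perfect module $x$. This is the case in which \cite[\S5]{Ste} defines the idempotent $\Gamma_P\one$. When $\Mod(A)$ acts on a compactly generated triangulated category $\cK$, the point $P$ lies in the support of $M\in\cK$ if $\Gamma_P\one*M\neq0$.

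\begin{cor}\label{cor_actions}
Let $(y,v)$ range over the non-nilpotent central self-maps of the generators $y$ of $\thick(x)$. The sets $\supp(y/v)$ form a directed family with union $\cV(P)\setminus\{P\}$. Consequently $P$ is not in the support of $M\in\cK$ if and only if $x*M$ lies in the localizing subcategory generated by the objects $(y/v)*N$ with $N\in\cK$.
\end{cor}
\begin{proof}
A central self-map which is nilpotent at $P$ has a cone supported on all of $\cV(P)$, so it is nilpotent. Hence Theorem \ref{thm_general} applies to the class of generators of $\thick(x)$, and it identifies the union $W$ of the sets $\supp(y/v)$. Tensor products show that the family is directed.

Now $\Gamma_P\one\simeq\Gamma_{\cV(P)}\one\otimes L_W\one$, and $\Gamma_{\cV(P)}\one$ generates the same localizing subcategory as $x$. So $\Gamma_P\one*M=0$ exactly when $L_W\one*(x*M)=0$. The kernel of $L_W\one*(-)$ is generated by the stated objects \cite[\S4]{Ste}.
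\end{proof}

Localizing $y$ away from $y/v$ gives the telescope $y[v^{-1}]$. So the functors defining these supports are built from Koszul objects and telescopes, as they are in \cite{BIK}, provided we allow self-maps of objects other than the unit.

We finish with two consequences for the comparison map $\rho$ of \cite{BaSSS}.

\begin{cor}\label{cor_generic}
If a prime number is nilpotent in $\pi_0A$, then the fibre of $\rho$ over each minimal prime is a single point. In particular, if every homogeneous element of $\pi_*A$ is nilpotent or invertible, then $\Perf(A)$ has no proper non-zero thick subcategory.
\end{cor}
\begin{proof}
The fibre over a minimal prime $\fp$ is $\Spc(A_\fp)$ \cite{BaSSS}. Every self-map of the unit of $\Perf(A_\fp)$ is nilpotent or invertible. Apply the last statement of Theorem \ref{thm_periodicity} with $x=A_\fp$.
\end{proof}

\begin{cor}\label{cor_coherent}
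Suppose $\pi_*A$ is graded coherent. Then there are no specializations between distinct points in a fibre of $\rho$. In particular the Krull dimension of $\Spc(A)$ is at most that of $\Spec^h\pi_*A$.
\end{cor}
\begin{proof}
Let $P$ and $Q$ be distinct points over $\fp$, and localize at $\fp$. By Theorem \ref{thm_separation} we may assume that there is a module $y$, non-zero at both points, with a central self-map $v$ which is nilpotent at $P$ and invertible at $Q$.

By coherence $\pi_*\End(y)$ is finitely generated over $\pi_*A$. So $v^ag(v)\in\fp\cdot\pi_*\End(y)$ for some $a$ and some homogeneous polynomial $g$ with invertible constant term. It follows that $g(v)$ is nilpotent at $Q$ and invertible at $P$. Thus $\supp(y/v)$ contains $P$ but not $Q$, while $\supp(y/g(v))$ contains $Q$ but not $P$.
\end{proof}

\end{document}
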